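\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\dg}{\partial_\infty\Gamma}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\ii}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\sv}{\mathsf v}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\var}{var}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
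\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title[Exotic components of Anosov representations]{Exotic components and degenerations of Anosov surface group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $d\geq 3$ the Borel Anosov representations of a closed surface group in $\SL(d,\C)$ form infinitely many connected components, even up to the action of the mapping class group. They are distinguished by a class in $H^1(S,\Z)$ which vanishes on deformations of real representations, and which we prove takes every value. We then study how these components degenerate: for $d=3$ arbitrarily many of them share a boundary point, and for $d\geq 6$ a single representation lies in the closure of infinitely many components of $1$--Anosov representations. Both phenomena also occur for $2$--Anosov representations in real groups.
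\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be the fundamental group of a closed oriented surface $S$ of genus $g\geq2$. The Anosov representations of $\G$ in a semisimple Lie group $G$, introduced in \cite{Lab,GW}, form an open subset of $\Hom(\G,G)$. Two basic problems about this set are to find its connected components and to understand how they degenerate. For $G=\PSL(2,\C)$ it is quasi-Fuchsian space, which is connected by the work of Bers.

In higher rank both problems have been studied for families built around Fuchsian representations. Hitchin components consist entirely of Anosov representations \cite{Lab}, and inside $\SL(d,\C)$ they are surrounded by the quasi-Hitchin representations \cite{DS}. Non-Hitchin Borel Anosov representations in real groups were found by Barbot \cite{Bar} and, recently, by Yao--Zhang \cite{YZ}. Beyrer--Pozzetti \cite{BP} proved that $k$--positive representations form components of the set of $k$--Anosov representations, and that their limits remain $(k-3)$--positive. They pointed out that little is known about the way in which general Anosov representations degenerate. Bobb--Farre \cite{BF} have since described the boundary of the Anosov coaffine representations.

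In this paper we show that outside of such families the answer to both problems is very different from the one in $\PSL(2,\C)$. There are infinitely many components, and infinitely many of them can have a common limit.

We distinguish components by the following invariant. Let $\rho:\G\to\SL(d,\C)$ be $1$--Anosov with boundary map $\xi^1:\dg\to\mathbb P(\C^d)$. Choose a nonzero vector $v(x)\in\xi^1(x)$ depending continuously on $x$, and write $\rho(\g)v(x)=a(\g,x)\,v(\g x)$.

\begin{defn}
The \emph{winding class} $w(\rho)\in\Hom(\G,\Z)=H^1(S,\Z)$ assigns to $\g$ the degree of the loop $a(\g,\cdot):\dg\to\C^*$.
\end{defn}

This is an instance of the characteristic classes of Guichard--Wienhard \cite{GWinv}: up to sign, it is the integral along the fibers of $T^1S\to S$ of the first Chern class of the line bundle defined by $\xi^1$. It is constant on components and vanishes on real representations, in particular on $k$--positive ones. We are not aware of an earlier example for which it is nonzero. Our first result is that it satisfies no constraint, not even an inequality of Milnor--Wood type.

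\begin{thmA}\label{thmA}
Let $d\geq3$. Every class in $H^1(S,\Z)$ is the winding class of a Borel Anosov representation $\G\to\SL(d,\C)$. In particular the Borel Anosov representations, as well as the $1$--Anosov representations, form infinitely many connected components, which fall into infinitely many orbits of $\Out(\G)$.
\end{thmA}

We call a component \emph{exotic} if its winding class is nonzero. A representation in an exotic component cannot be deformed through $1$--Anosov representations to a real one, not even after restriction to a finite index subgroup.

Our second result shows that a limit of Anosov representations does not remember the component it comes from. For an oriented non-separating simple closed curve $c$ we denote by $[c]\in H^1(S,\Z)$ its Poincar\'e dual.

\begin{thmA}\label{thmB}
Let $c\subset S$ be a non-separating simple closed curve.
\begin{enumerate}
\item For every $M\geq 1$ there is a representation $\rho_\infty:\G\to\SL(3,\C)$ in the closure of $M$ components of Borel Anosov representations whose winding classes are $[c],2[c],\ldots,M[c]$, for a suitable orientation of $c$.
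\item For every $d\geq6$ there is a representation $\rho_\infty:\G\to\SL(d,\C)$ in the closure of infinitely many components of $1$--Anosov representations, no two of which are in the same $\Out(\G)$--orbit.
\end{enumerate}
In both cases $\rho_\infty$ is the composition of a geometrically finite Kleinian representation, in which $c$ is parabolic, with a linear representation of $\SL(2,\C)$.
\end{thmA}

That two components of convex cocompact Kleinian groups can have intersecting closures was discovered by Anderson--Canary \cite{AC}, and Holt \cite{Holt} showed that any finite number of them can meet at one point. These examples require groups more complicated than $\G$, for which one only sees quasi-Fuchsian space bumping into itself \cite{McM}. Moreover, for $3$--manifolds with incompressible boundary the components never accumulate \cite{ACM}. By Theorem \ref{thmB}(2) this local finiteness fails in higher rank, already for surface groups.

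Forgetting the complex structure we obtain examples in the real groups considered in \cite{BP}.

\begin{corA}\label{corC}
For $n\geq6$ the set of $2$--Anosov representations $\G\to\SL(n,\R)$ has infinitely many $\Out(\G)$--orbits of components containing no $1$--Anosov representation, and hence no $k$--positive one. For $n\geq12$ infinitely many of these components have a common boundary point.
\end{corA}

\subsection*{Ideas in the proofs}
We cut $S$ along $c$ and start from a cusped hyperbolic structure on the complement, composed with the irreducible representation of dimension $d$. We perturb it so that both cusps acquire the eigenvalues $e^{\lambda_1},\ldots,e^{\lambda_d}$, and reglue with an element $Z$ of the centralizer. The behaviour of the resulting representation $\rho_{\lambda,Z}$ is governed by the exponential polynomial
\[
F(s)=\sum_{l=1}^d\frac{e^{\lambda_l s}}{\prod_{a\neq l}(\lambda_l-\lambda_a)}
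\]
and by its twists by $Z^{\pm1}$. Roughly, $F(s)$ measures the transversality of two limit points on the same side of the axis of $c$ which are $s$ periods apart, and the twists do the same for points on opposite sides.

Theorem \ref{t.anosov} says that $\rho_{\lambda,Z}$ is Anosov when the powers of $c$, twisted or not, stay projectively close to their cusped models. It is in the spirit of Weisman's peripheral stability \cite{Wei}; we give a direct proof because we also need to locate the boundary map. Theorem \ref{t.winding} then computes $w(\rho_{\lambda,Z})$ as an explicit winding number.

For Theorem \ref{thmA} we make the second eigenvalue of $Z$ very large, as in Goldman's bulging deformation \cite{Gol2}, and give $\lambda_2$ a small imaginary part. The second exponential then dominates over a long range when $c$ is crossed in one direction, and never when it is crossed in the other, so its rotation is counted only once.

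For Theorem \ref{thmB} we take for $Z$ the translation by $\ii H$. The representation is Anosov if the nontrivial zeros of $F$ stay away from the lines $\Im s=0,\pm H$, and its winding class is a signed count of the zeros between these lines (Proposition \ref{p.zeros}). As $\lambda\to0$ the zeros escape to infinity, and we arrange that they do so between the lines. This mechanism is modelled on the wrapping of Anderson--Canary \cite{AC}.

\subsection*{Structure of the paper}
Section \ref{s.prelim} collects preliminaries. In Section \ref{s.pinch} we construct the representations $\rho_{\lambda,Z}$ and prove the criterion for them to be Anosov, and in Section \ref{s.winding} we compute their winding class. Theorem \ref{thmA} is proved in Section \ref{s.exotic}, Theorem \ref{thmB} and Corollary \ref{corC} in Section \ref{s.degen}. Section \ref{s.ex} contains examples and the questions that we leave open.

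\section{Preliminaries}\label{s.prelim}

\subsection{Notation}
\begin{itemize}
\item $|\cdot|$ is a word length on $\G$. We fix an orientation of the circle $\dg$.
\item $\ii=\sqrt{-1}$, and $e_1,\ldots,e_d$ is the standard basis of $\C^d$.
\item $[\,\cdot\,]$ denotes the projective class of a nonzero vector or endomorphism, and $\dist$ is the angle metric on any projective space.
\item $\sigma_1(M)\geq\sigma_2(M)\geq\cdots$ are the singular values of $M$. If $\sigma_1>\sigma_2$, then $U(M)$ is the major axis of the image under $M$ of the unit ball.
\item For a continuous $f:\R\to\C^*$ we denote by $\var f$ the total increment of a continuous argument of $f$, whenever this argument has limits at $\pm\infty$.
\end{itemize}

\subsection{Anosov representations}
We use the characterization of \cite{KLP,BPS} as a definition.

\begin{defn}
A representation $\rho:\G\to\GL(d,\C)$ is \emph{$k$--Anosov} if there is $K>0$ such that
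\[
\frac{\sigma_k}{\sigma_{k+1}}(\rho(\g))\geq K^{-1}e^{|\g|/K}\quad\text{for all }\g\in\G.
\]
It is \emph{Borel Anosov} if it is $k$--Anosov for $k=1,\ldots,d-1$.
\end{defn}

We need the following standard facts \cite{GW,BPS}. Being $k$--Anosov is an open condition. It is equivalent to being $(d-k)$--Anosov, and to $\wedge^k\rho$ being $1$--Anosov. A $k$--Anosov representation has an equivariant boundary map $\xi^k$ to the Grassmannian of $k$--planes, and $\xi^k(x)$ is continuous in $(\rho,x)$. For $k=1$ we have $\xi^1(x)=\lim U(\rho(\g_n))$ whenever $\g_n\to x$.

Multiplying $\rho$ by a character $\G\to\C^*$ changes neither the Anosov property nor the boundary maps. As $H_1(S,\Z)$ is free, every representation, and every path of representations, in $\GL(d,\C)$ can be normalized in this way to take values in $\SL(d,\C)$. We therefore work in $\GL(d,\C)$.

\subsection{The winding class}\label{s.class}
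Let $P$ be a continuous $\rho$--equivariant field of oriented real planes over $\dg$. The two cases of interest are $P=\xi^1$ for a complex $1$--Anosov representation, and $P=\xi^2$ for a real $2$--Anosov representation preserving an orientation of $\xi^2$. In an oriented trivialization of $P$, the element $\g$ acts by a loop $a(\g,\cdot):\dg\to\GL^+(2,\R)$. We let $w(\rho)(\g)$ be its class in $\pi_1(\GL^+(2,\R))=\Z$.

\begin{lem}\label{l.class}
\leavevmode
\begin{enumerate}
\item $w(\rho)$ is a homomorphism. It is independent of the trivialization, constant along deformations of $(\rho,P)$, and unchanged if $\rho$ is multiplied by a character.
\item The largest integer dividing $w(\rho)$ is invariant under $\Out(\G)$. If $w(\rho)\neq0$, the same holds for the restriction of $\rho$ to any finite index subgroup.
\item If $P$ contains a continuous equivariant field of real lines, then $w(\rho)=0$.
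\end{enumerate}
\end{lem}

\begin{proof}
Since $\G$ preserves the orientation of $\dg$, precomposition with $\g$ does not change the class of a loop. Together with the cocycle identity for $a$ this gives (1). For (2) note that $w(\rho\circ\phi)=\pm w(\rho)\circ\phi$ for every automorphism $\phi$, and that $w$ commutes with restriction. In (3) the line field is a map $f:\dg\to\R\mathbb P^1$ with $f(\g x)=a(\g,x)f(x)$. Hence $\deg f=\deg f+2w(\rho)(\g)$.
\end{proof}

\subsection{Products of maps of almost rank one}
The next lemma is a version of the avalanche principle of Goldstein--Schlag \cite{GS}.

\begin{lem}\label{l.avalanche}
Let $0<\kappa\leq1$ and $\eps\leq\kappa^2/24$. Let $M_1,\ldots,M_n$ be invertible matrices with $\|M_m-u_m\otimes\alpha_m\|\leq\eps$, where $u_m$ are unit vectors and $\alpha_m$ are unit covectors with $|\alpha_m(u_{m+1})|\geq\kappa$. Then $M=M_1\cdots M_n$ satisfies
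\[
\frac{\sigma_2}{\sigma_1}(M)\leq\prod_{m=1}^n\frac{8\,\sigma_2(M_m)}{\kappa^2},\qquad \dist(U(M),[u_1])=O(\eps/\kappa^2),
\]
and each factor in the product is at most $1/3$.
\end{lem}

\begin{proof}
If $v$ is a unit vector with $|\alpha_m(v)|\geq3\kappa/4$, then $\|M_mv\|\geq\kappa/2$, and $M_mv/\|M_mv\|$ is within $3\eps/\kappa\leq\kappa/4$ of a unit multiple of $u_m$. Starting from a unit vector $v$ with $|\alpha_n(v)|=1$, we obtain by induction that $\|Mv\|\geq(\kappa/2)^n$ and $\dist([Mv],[u_1])=O(\eps/\kappa)$.

On the other hand $\sigma_1\sigma_2(M)\leq\prod\sigma_1\sigma_2(M_m)\leq\prod2\sigma_2(M_m)$, and $\sigma_2(M_m)\leq\eps$. This gives the first estimate. The component of $Mv$ orthogonal to $U(M)$ has norm at most $\sigma_2(M)\leq(8\eps/\kappa^2)^n\|Mv\|$, which gives the second.
\end{proof}

\section{Anosov representations with a pinched curve}\label{s.pinch}

\subsection{The construction}
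Fix a non-separating simple closed curve $c$ and let $\G_c$ be the fundamental group of $S\setminus c$. Then
\[
\G_c=\Big\langle a_l,b_l,c_1,c_2\ \Big|\ \prod_{l=1}^{g-1}[a_l,b_l]=c_2c_1^{-1}\Big\rangle,\qquad
\G=\langle\G_c,t\mid tc_1t^{-1}=c_2\rangle .
\]
We orient $c$ so that $[c]$, which vanishes on $\G_c$, takes the value $1$ on $t$.

Let $j:\G_c\to\SL(2,\R)$ be the holonomy of a hyperbolic structure of finite area. We choose the lift for which $j(c_1)$ and $j(c_2)$ have trace $2$; it is obtained by pinching $c$ in a Fuchsian representation $\G\to\SL(2,\R)$ for which $c$ has positive trace. The loops $c_1,c_2$ go around their cusps in opposite directions. Hence, possibly after conjugating $j$ by a reflection,
\[
j(c_l)=g_l\begin{pmatrix}1&1\\0&1\end{pmatrix}g_l^{-1},\qquad g_l\in\GL(2,\R),\quad\det g_1=1,\quad\det g_2=-1 .
\]
We denote by $p_l=g_l\infty$ the two parabolic fixed points.

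Let $N$ be the matrix with ones just above the diagonal and zeros elsewhere. Let $\tau:\GL(2,\C)\to\GL(d,\C)$ be the $(d-1)$--th symmetric power, in a basis for which $\tau\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)=e^{sN}$. The Veronese curve is given by $\sv(s)=[e^{sN}e_d]$ and $\sv(\infty)=[e_1]$. We set $G_l=\tau(g_l)$ and, for $\lambda\in\C^d$ and $s\in\C$,
\[
C(\lambda)=\diag(\lambda_1,\ldots,\lambda_d)+N,\qquad A^s=\exp(sC(\lambda)),\qquad A=A^1 .
\]

\begin{lem}
For $\lambda$ near $0$ there are representations $\rho_\lambda:\G_c\to\GL(d,\C)$, depending continuously on $\lambda$, with $\rho_0=\tau\circ j$ and $\rho_\lambda(c_l)=G_lAG_l^{-1}$ for $l=1,2$.
\end{lem}

\begin{proof}
We have to write $G_2AG_2^{-1}G_1A^{-1}G_1^{-1}\in\SL(d,\C)$ as a product of $g-1$ commutators. The product of commutators is a submersion onto $\SL(d,\C)$ at every irreducible tuple \cite{Gol1}. The elements $\rho_0(a_l),\rho_0(b_l)$ form such a tuple, because $j(a_1),j(b_1)$ generate a Zariski dense subgroup of $\SL(2,\C)$.
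\end{proof}

For an invertible matrix $Z$ commuting with $C(\lambda)$, we extend $\rho_\lambda$ to a representation $\rho_{\lambda,Z}$ of $\G$ by
\[
\rho_{\lambda,Z}(t)=G_2ZG_1^{-1}.
\]

The limit set of $\G_c$ in $\dg$ is a Cantor set. Its complementary arcs are the $\G_c$--translates of two arcs $J_1,J_2$, where $J_l$ is bounded by the fixed points of $c_l$. Collapsing the closures of these arcs gives a continuous, monotone, $\G_c$--equivariant map
\[
\pi:\dg\to\R\mathbb P^1,\qquad\pi(J_l)=p_l .
\]
If $I_l$ denotes the complement of $\overline{J_l}$, then $tJ_1=I_2$.

\subsection{Admissible parameters}
Let $E_k$ be the endomorphism of $\wedge^k\C^d$ that sends $e_{d-k+1}\wedge\cdots\wedge e_d$ to $e_1\wedge\cdots\wedge e_k$ and kills the other basis vectors. Then $[\wedge^ke^{sN}]\to[E_k]$ as $|s|\to\infty$.

\begin{defn}\label{d.adm}
The pair $(\lambda,Z)$ is \emph{$(k,\eta)$--admissible} if $\max_l|\lambda_l|\leq\eta$ and
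\begin{enumerate}
\item $\Re\lambda_1\geq\cdots\geq\Re\lambda_d$, with $\Re\lambda_k>\Re\lambda_{k+1}$ and $\Re\lambda_{d-k}>\Re\lambda_{d-k+1}$;
\item $\dist([\wedge^kA^s],[\wedge^ke^{sN}])\leq\eta$ for all $s\in\R$;
\item $\dist([\wedge^k(Z^{\pm1}A^s)],[E_k])\leq\eta$ for all $s\in\R$ and both signs.
\end{enumerate}
\end{defn}

\begin{thm}\label{t.anosov}
For every $\eps>0$ there is $\eta>0$ such that, if $(\lambda,Z)$ is $(k,\eta)$--admissible, then $\rho_{\lambda,Z}$ is $k$--Anosov. If $k=1$, its boundary map satisfies
\[
\dist(\xi^1(x),\sv(\pi(x)))\leq\eps\quad\text{for all }x\in\dg .
\]
\end{thm}

\begin{proof}
Write $\rho=\rho_{\lambda,Z}$. Choose unit vectors $u_x$ and unit covectors $\alpha_x$, for $x\in\R\mathbb P^1$, such that
\[
[u_{h\infty}\otimes\alpha_{h'\infty}]=[\wedge^k\tau(h)\,E_k\,\wedge^k\tau(h')^{-1}]\quad\text{for all }h,h'\in\GL(2,\R).
\]
We have $\alpha_x(u_y)\neq0$ for $x\neq y$.

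Remove from $\HH^2$ a $\G_c$--invariant family of open horoballs with disjoint closures, centered at the parabolic points, and call $Y$ what remains. Choose a compact set $B\subset Y$ whose translates cover $Y$, and a point $o\in B$. By compactness there is $\kappa\in(0,1]$ such that $|\alpha_x(u_y)|\geq\kappa$ whenever the geodesic $(x,y)$ meets $B$. Fix $\eps'\leq\kappa^2/24$, small compared to $\eps\kappa^2$. We will choose a large constant $T$ depending on $\eps'$, and then $\eta$ depending on $T$.

\smallskip\noindent\textbf{Step 1: Cutting an element into blocks.}
Let $\g=\delta_0t^{\epsilon_1}\delta_1\cdots t^{\epsilon_r}\delta_r$ be a reduced form in the HNN extension, with $\delta_i\in\G_c$ and $\epsilon_i=\pm1$. Put $\g_0=1$ and $\g_i=\delta_0t^{\epsilon_1}\cdots\delta_{i-1}t^{\epsilon_i}$. Define $y_0=z_r=o$ and, for $1\leq i\leq r$,
\[
(z_{i-1},y_i)=(p_2,p_1)\ \text{ if }\epsilon_i=1,\qquad (z_{i-1},y_i)=(p_1,p_2)\ \text{ if }\epsilon_i=-1 .
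\]
Take $r+1$ copies of $\HH^2$, and in the $i$--th copy the geodesic $\ell_i$ from $y_i$ to $\delta_iz_i$. For $0<i<r$ these two ideal points are distinct, because the form is reduced. We regard the concatenation of $\ell_0,\ldots,\ell_r$ as one path, along which points of different copies are at infinite distance.

Mark the initial point $o$. After each marked point, mark the first point of the path that lies in $Y$ and is at least $T$ further along, as long as there is one. If the $m$--th marked point lies on $\ell_i$, choose $\delta\in\G_c$ such that it belongs to $\delta B$, with $\delta=1$ for $m=0$. Give it the label $\g_i\delta\in\G$, and let $(x_m^-,x_m^+)$ be the endpoints of the complete oriented geodesic containing $\delta^{-1}\ell_i$. This geodesic meets $B$, so
\begin{equation}\label{e.kappa}
|\alpha_{x_m^-}(u_{x_m^+})|\geq\kappa .
\end{equation}
Let the \emph{block} $\beta_m$ be the inverse of the $(m-1)$--th label times the $m$--th label. Then $\g=\beta_1\cdots\beta_n\beta'$, where $\beta'$ lies in a finite set depending only on $T$.

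Between two consecutive marked points the path either has length exactly $T$, or enters a horoball within distance $T$ of the first one and stays in it until the second. In the latter case it may pass to the next copy of $\HH^2$ through the center of the horoball. Only finitely many horoballs come within distance $T$ of $B$. Hence there is a finite set $\Phi_T\subset\G_c$ such that each block has one of the forms
\[
h\,c_l^{\,p}\,h',\qquad h\,c_2^{\,p}t\,h',\qquad h\,c_1^{\,p}t^{-1}h',\qquad\text{with }h,h'\in\Phi_T,\ p\in\Z .
\]
In the second case $x_{m-1}^+=hp_2$ and $x_m^-=h'^{-1}p_1$. In the third the same holds with $p_1$ and $p_2$ exchanged.

\smallskip\noindent\textbf{Step 2: Blocks have almost rank one.}
We claim that, for suitable $T$ and $\eta$, a scalar multiple $M_m$ of $\wedge^k\rho(\beta_m)$ satisfies
\begin{equation}\label{e.block}
\|M_m-u_{x_{m-1}^+}\otimes\alpha_{x_m^-}\|\leq\eps' .
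\end{equation}

Suppose that $\beta_m=hc_l^{\,p}h'$. The geodesic $(x_{m-1}^-,x_{m-1}^+)$ is the image of $(x_m^-,x_m^+)$ under $j(\beta_m)$. It passes through $B$ and, at least $T$ later, through $j(\beta_m)B$. By the Cartan decomposition in $\SL(2,\R)$, the distance from $[\wedge^k\rho_0(\beta_m)]$ to $[u_{x_{m-1}^+}\otimes\alpha_{x_m^-}]$ tends to $0$ uniformly as $T\to\infty$. Fix $T$ so that it is much smaller than $\eps'$. Now
\[
\rho(\beta_m)=\rho_\lambda(h)\,G_lA^pG_l^{-1}\rho_\lambda(h'),
\]
and $\Phi_T$ is finite. By Definition \ref{d.adm}(2), the distance from $[\wedge^k\rho(\beta_m)]$ to $[\wedge^k\rho_0(\beta_m)]$ tends to $0$ with $\eta$, uniformly in $p$.

Suppose that $\beta_m=hc_2^{\,p}th'$. Then $\rho(\beta_m)=\rho_\lambda(h)\,G_2A^pZG_1^{-1}\rho_\lambda(h')$. By Definition \ref{d.adm}(3), as $\eta\to0$ the class of its $k$--th exterior power tends, uniformly in $p$, to
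\[
[\wedge^k\tau(j(h)g_2)\,E_k\,\wedge^k\tau(g_1^{-1}j(h'))]=[u_{hp_2}\otimes\alpha_{h'^{-1}p_1}].
\]
The third form is treated in the same way, with $Z^{-1}$ in place of $Z$. This proves \eqref{e.block}.

\smallskip\noindent\textbf{Step 3: Conclusion.}
By \eqref{e.kappa} and \eqref{e.block}, Lemma \ref{l.avalanche} applies to $M_1\cdots M_n$. By Definition \ref{d.adm}(1), both $\wedge^kA$ and its inverse are proximal. So there is $K>0$, depending on $\rho$, such that a block with exponent $p$ satisfies
\[
\log\frac{\kappa^2}{8\sigma_2(M_m)}\geq\max\Big\{1,\frac{|p|}{K}-K\Big\},\qquad|\beta_m|\leq K(1+|p|).
\]
Summing over the blocks, $\log\frac{\sigma_1}{\sigma_2}(\wedge^k\rho(\g))$ grows linearly with $|\g|$. Thus $\rho$ is $k$--Anosov.

Let now $k=1$. If $x\in\delta J_l$ with $\delta\in\G_c$, and $\g$ is close enough to $x$, then the reduced form of $\g$ has $r\geq1$ and $\delta_0z_0=\delta p_l$. Hence $x_0^+=\pi(x)$, and Lemma \ref{l.avalanche} shows that $U(\rho(\beta_1\cdots\beta_n))$ is within $\eps$ of $\sv(\pi(x))$. As $\g\to x$, also $\beta_1\cdots\beta_n\to x$, and we obtain the estimate at $x$. Such points $x$ are dense in $\dg$, and both maps are continuous.
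\end{proof}

\section{The winding class of a pinched representation}\label{s.winding}

We now read the winding class off the upper right matrix entries
\[
F(s)=(A^s)_{1d},\qquad F_Z(s)=(ZA^s)_{1d}.
\]
The function $F$ is the solution of $\prod_l(\partial-\lambda_l)F=0$ with $F(s)\sim s^{d-1}/(d-1)!$ at $0$; we call it the \emph{fundamental solution} with exponents $\lambda$. If the $\lambda_l$ are distinct and $z_l$ is the eigenvalue of $Z$ on the $\lambda_l$--eigenline of $C(\lambda)$, then
\begin{equation}\label{e.F}
F_Z(s)=\sum_{l=1}^dz_l\,q_l(\lambda)\,e^{\lambda_ls},\qquad q_l(\lambda)=\prod_{a\neq l}(\lambda_l-\lambda_a)^{-1}.
\end{equation}
As soon as Definition \ref{d.adm}(1) holds for $k=1$, the terms $l=1$ and $l=d$ make sense and give the asymptotics of $F_Z$ as $\Re s\to+\infty$ and $\Re s\to-\infty$ in any horizontal strip. In particular the function
\[
Q(s)=\frac{F_Z(s)\,F_{Z^{-1}}(s)}{F(s+\ii)\,F(s-\ii)}
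\]
tends to $1$ as $s\to\pm\infty$.

\begin{thm}\label{t.winding}
If $\eta$ is small and $(\lambda,Z)$ is $(1,\eta)$--admissible, then none of the four factors of $Q$ vanishes on $\R$, and
\[
w(\rho_{\lambda,Z})=\pm\frac{\var Q}{2\pi}\,[c],
\]
where the sign does not depend on $(\lambda,Z)$.
\end{thm}

\begin{proof}
Write $\rho=\rho_{\lambda,Z}$. In this proof $o(1)$ denotes a quantity that tends to $0$ with $\eta$, uniformly in all other variables.

Let $\phi_\pm(v)$ be the first coordinate of $A^{\pm\ii}v$, so that $\phi_\pm(A^se_d)=F(s\pm\ii)$. For $\lambda=0$ this is $(s\pm\ii)^{d-1}/(d-1)!$, whose modulus is comparable to $\|e^{sN}\|$ for real $s$. By Definition \ref{d.adm}(2), $|F(s\pm\ii)|$ is therefore comparable to $\|A^s\|$. Together with Definition \ref{d.adm}(3) this gives the first claim. It also shows that, for $v=e_d+o(1)$ and $s\in\R$,
\begin{equation}\label{e.approx}
\begin{aligned}
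\phi_\pm(A^sv)&=(1+o(1))\,F(s\pm\ii),\\
\phi_-(ZA^sv)&=(1+o(1))\,F_Z(s),\\
\phi_+(Z^{-1}A^sv)&=(1+o(1))\,F_{Z^{-1}}(s).
\end{aligned}
\end{equation}

\smallskip\noindent\textbf{Step 1: Trivializations.}
For $z$ in the lower half-plane, let $\theta_z$ be a covector defining the osculating hyperplane of the Veronese curve at $z$. It does not vanish on $\sv(\R\mathbb P^1)$, and $\theta_z/\theta_{z'}$ has degree zero on this circle, because the half-plane is connected. By Theorem \ref{t.anosov}, for finitely many given points $z$ and small $\eta$, the same holds on $\xi^1(\dg)$, for all covectors close to the $\theta_z$. Each such covector trivializes the line bundle $\xi^1$.

If $\delta$ is a generator of $\G_c$, then $\theta_z\circ\rho(\delta)$ is close to a multiple of $\theta_{\delta^{-1}z}$. Hence $w(\rho)$ vanishes on $\G_c$, and it remains to compute $w(\rho)(t)$.

The covectors $\phi_+\circ G_1^{-1}$ and $\phi_-\circ G_2^{-1}$ are close to multiples of $\theta_{g_1(-\ii)}$ and $\theta_{g_2(\ii)}$. Both points are in the lower half-plane, since $\det g_1>0>\det g_2$. So $w(\rho)(t)$ is the degree of the map $\psi:\dg\to\C^*$ given by
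\[
\psi(x)=\frac{\phi_-(G_2^{-1}\rho(t)v)}{\phi_+(G_1^{-1}v)}=\frac{\phi_-(ZG_1^{-1}v)}{\phi_+(G_1^{-1}v)},\qquad 0\neq v\in\xi^1(x).
\]

\smallskip\noindent\textbf{Step 2: The two sides of the axis.}
The map $s_l=g_l^{-1}\circ\pi:I_l\to\R$ is continuous and monotone, and $s_l(c_lx)=s_l(x)+1$. Therefore the line $A^{-s_l(x)}G_l^{-1}\xi^1(x)$ is a $c_l$--invariant function of $x\in I_l$. On $\{0\leq s_l\leq1\}$ it is within $o(1)$ of $[e_d]$, by Theorem \ref{t.anosov}. Thus
\[
G_l^{-1}\xi^1(x)=[A^{s_l(x)}(e_d+o(1))]\quad\text{for all }x\in I_l .
\]
For $x\in J_1$ we have $tx\in I_2$ and $G_1^{-1}\xi^1(x)=Z^{-1}G_2^{-1}\xi^1(tx)$. Using \eqref{e.approx} we obtain
\[
\psi(x)=(1+o(1))\cdot
\begin{cases}
F_Z(s)/F(s+\ii),& x\in I_1,\ s=s_1(x),\\
F(s-\ii)/F_{Z^{-1}}(s),& x\in J_1,\ s=s_2(tx).
\end{cases}
\]
On both arcs, $s$ goes from $-\infty$ to $+\infty$ as $x$ goes from the repelling to the attracting fixed point of $c_1$. The circle runs through one arc in this direction and through the other in the opposite one. Hence $2\pi\deg\psi=\pm\var Q+o(1)$. Both $2\pi\deg\psi$ and $\var Q$ belong to $2\pi\Z$, so the error term vanishes.
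\end{proof}

\section{Exotic components}\label{s.exotic}

\subsection{Rescaling the eigenvalues}
Let $\Delta_k(M)$ be the upper right $k\times k$ minor of $M$. Let $\nu\in\C^d$ have distinct entries, and let $M$ commute with $C=C(\nu)$ and have eigenvalues $m_l$. The vectors $e_d,Ce_d,\ldots,C^{k-1}e_d$ differ from $e_d,\ldots,e_{d-k+1}$ by a unitriangular change of basis, and likewise for the covectors $e_1^*C^a$ and $e_1^*,\ldots,e_k^*$. The Cauchy--Binet formula therefore gives
\begin{equation}\label{e.minor}
\Delta_k(M)=\pm\det\Big(\sum_lq_l(\nu)m_l\nu_l^{a+b}\Big)_{0\leq a,b<k}=\pm\sum_{|I|=k}V_I^2\prod_{l\in I}q_l(\nu)m_l ,
\end{equation}
where $V_I\neq0$ is the Vandermonde determinant of $(\nu_l)_{l\in I}$.

For $z\in(\C^*)^d$ we denote by $Z(\nu,z)$ the matrix that commutes with $C(\nu)$ and acts by $z_l$ on its $\nu_l$--eigenline.

\begin{lem}\label{l.rescale}
Let $\Re\nu_1>\cdots>\Re\nu_d$. Assume that for all $\sigma\in\R$
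\begin{enumerate}
\item[(a)] $\Delta_k(\exp C(\sigma\nu))\neq0$, and
\item[(b)] $\Delta_k\big(Z(\nu,z)^{\pm1}\exp(\sigma C(\nu))\big)\neq0$.
\end{enumerate}
Then for every $\eta>0$ the pair $(\eps\nu,Z(\eps\nu,z))$ is $(k,\eta)$--admissible if $\eps>0$ is small. Condition (2) of Definition \ref{d.adm} only uses (a), and holds uniformly for $\nu$ in a compact set of such vectors.
\end{lem}

\begin{proof}
Let $D_r=\diag(r^{d-1},\ldots,r,1)$. Conjugation by $D_r$ multiplies each $k\times k$ minor by a power of $r$, and $\Delta_k$ alone gets the highest power. So if $|\Delta_k(M)|\geq\kappa\|\wedge^kM\|$ and $|r|\geq1$, then
\begin{equation}\label{e.conj}
\dist([\wedge^k(D_rMD_r^{-1})],[E_k])=O(1/\kappa|r|).
\end{equation}

For $\lambda=\eps\nu$ and $Z=Z(\eps\nu,z)$ we have
\[
Z^{\pm1}A^s=D_{1/\eps}\,M^\pm(\eps s)\,D_{1/\eps}^{-1},\qquad M^\pm(\sigma)=Z(\nu,z)^{\pm1}\exp(\sigma C(\nu)).
\]
As $\sigma\to+\infty$ or $\sigma\to-\infty$, a single term dominates in \eqref{e.minor}, and it is comparable to $\|\wedge^kM^\pm(\sigma)\|$. By (b), the ratio $|\Delta_k(M^\pm(\sigma))|/\|\wedge^kM^\pm(\sigma)\|$ is thus bounded below on $\R$. Condition (3) follows from \eqref{e.conj}.

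We turn to condition (2). Note that $\exp(\sigma C(\nu))=D_\sigma\exp(C(\sigma\nu))D_\sigma^{-1}$ for $\sigma\neq0$. By (a), the previous argument applies with $z=(1,\ldots,1)$ on $|\sigma|\geq1$. It shows that $[\wedge^kA^s]$ is within $O(\eps)$ of $[E_k]$ for $|s|\geq1/\eps$. For $1\leq|s|\leq1/\eps$ we write $A^s=D_s\exp(C(\eps s\nu))D_s^{-1}$; then (a) and \eqref{e.conj} bound this distance by $O(1/|s|)$. Hence there is $s_0$ such that (2) holds for $|s|\geq s_0$ and all small $\eps$. For $|s|\leq s_0$ it holds by continuity, as $\eps\to0$.
\end{proof}

\begin{lem}\label{l.real}
If $\nu^0\in\R^d$ is strictly decreasing, then condition (a) holds for all $k$ and all $\nu\in\C^d$ near $\nu^0$.
\end{lem}

\begin{proof}
Let $\mu\in\R^d$. If $\Delta_k(\exp C(\mu))=0$, there is $v\neq0$ in the span of $e_{d-k+1},\ldots,e_d$ such that the first $k$ coordinates of $\exp(C(\mu))v$ vanish. The first coordinate of $\exp(sC(\mu))v$ is then a nonzero solution of $\prod_l(\partial-\mu_l)y=0$ which vanishes to order $d-k$ at $s=0$ and to order $k$ at $s=1$. By Rolle's theorem such a solution has at most $d-1$ real zeros, a contradiction.

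This proves (a) for $\nu^0$, and by continuity for nearby $\nu$ and bounded $\sigma$. For large $|\sigma|$ one term dominates in \eqref{e.minor}, uniformly for $\nu$ near $\nu^0$.
\end{proof}

\subsection{The proof of Theorem \ref{thmA}}
Every class in $H^1(S,\Z)$ is an integer multiple of the dual of a non-separating simple closed curve. By Theorems \ref{t.anosov} and \ref{t.winding} it is therefore enough to find, for each $m\in\Z$ and $\eta>0$, a pair $(\lambda,Z)$ which is $(k,\eta)$--admissible for all $k$ and has $\var Q=2\pi m$. The last assertion of the theorem then follows from Lemma \ref{l.class}.

For real parameters $\theta,\varphi,r$ we set
\[
\nu_l=-l,\quad z_l=\frac1{q_l}\quad(l\neq2),\qquad\qquad\nu_2=-2+\ii\theta,\quad z_2=\frac{e^{r+\ii\varphi}}{q_2},
\]
where $q_l=q_l(\nu)$. By \eqref{e.F}, for $\lambda=\eps\nu$ and $Z=Z(\eps\nu,z)$ we have $F_{Z^{\pm1}}(s)=\eps^{1-d}f_\pm(\eps s)$ with
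\[
f_+(\sigma)=\sum_{l\neq2}e^{-l\sigma}+e^{r+\ii\varphi}e^{\nu_2\sigma},\qquad
f_-(\sigma)=\sum_{l\neq2}q_l^2e^{-l\sigma}+q_2^2e^{-r-\ii\varphi}e^{\nu_2\sigma}.
\]

\smallskip\noindent\textbf{The function $f_+$.}
The function $h(\sigma)=e^{r-2\sigma}/\sum_{l\neq2}e^{-l\sigma}$ is strictly log-concave. Since $d\geq3$, it tends to $0$ at both ends. For large $r$ it exceeds $1$ exactly on an interval $(\sigma_-,\sigma_+)$, whose length tends to infinity with $r$. Choose
\[
\theta=\frac{2\pi m}{\sigma_+-\sigma_-},\qquad\varphi=-\theta\sigma_- .
\]
Then $f_+$ is a positive multiple of $1+h(\sigma)e^{\ii\theta(\sigma-\sigma_-)}$. Outside $[\sigma_-,\sigma_+]$ this has positive real part; it equals $2$ at $\sigma_\pm$ and tends to $1$ at $\pm\infty$. On $[\sigma_-,\sigma_+]$ it is $e^{\ii\theta(\sigma-\sigma_-)}$ times a function with positive real part. Hence $f_+$ has no real zero and $\var f_+=2\pi m$.

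\smallskip\noindent\textbf{The function $f_-$.}
As $r\to\infty$ we have $\theta\to0$, so the $q_l^2$ tend to positive numbers. Moreover $e^{-2\sigma}\leq e^{-\sigma}+e^{-d\sigma}$. For large $r$ it follows that $\Re f_->0$ on $\R$ and
\[
\var f_-=\arg q_1^2-\arg q_d^2,
\]
with principal values of the arguments. We fix such an $r$, large enough for Lemma \ref{l.real} to apply to $\nu$, and to the vectors obtained from $\nu$ by replacing $\theta$ with any $\theta'$ between $0$ and $\theta$.

\smallskip\noindent\textbf{The higher minors.}
Replace $z_l$ by $z_le^{\ii y\nu_l}$, with $y\in\R$. This replaces $\sigma$ by $\sigma\pm\ii y$ in condition (b) of Lemma \ref{l.rescale}. By \eqref{e.minor} the minors in (b) are nonzero entire functions of $\sigma$. So (b) holds for all $k$, provided $y$ avoids a countable set. If $y$ is small, then $\var(f_+f_-)$ is unchanged. We fix such a $y$. By Lemma \ref{l.rescale}, for small $\eps$ the pair $(\lambda,Z)$ is $(k,\eta)$--admissible for all $k$.

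\smallskip\noindent\textbf{The denominator.}
Let $\theta'$ vary between $0$ and $\theta$. For small $\eps$, condition (2) of Definition \ref{d.adm} holds throughout, so $F(s+\ii)F(s-\ii)$ has no real zero, as in the proof of Theorem \ref{t.winding}. For $\theta'=0$ this function is $|F(s+\ii)|^2>0$. At $+\infty$ and $-\infty$ it is asymptotic to positive multiples of $q_1^2$ and $q_d^2$ respectively. By continuity, for $\theta'=\theta$,
\[
\var\big(F(\cdot+\ii)F(\cdot-\ii)\big)=\arg q_1^2-\arg q_d^2 .
\]
Adding the three contributions gives $\var Q=2\pi m$.\qed

\section{Degenerations of exotic components}\label{s.degen}

In this section we take $Z=A^{\ii H}$ with $H>0$, and write $\rho_{\lambda,H}$ for $\rho_{\lambda,Z}$. Then $F_{Z^{\pm1}}(s)=F(s\pm\ii H)$. As $\lambda\to0$,
\[
\rho_{\lambda,H}\longrightarrow\tau\circ j_H,\qquad\text{where}\quad j_H|_{\G_c}=j,\quad j_H(t)=g_2\begin{pmatrix}1&\ii H\\0&1\end{pmatrix}g_1^{-1}.
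\]
For large $H$, the second Klein--Maskit combination theorem \cite{Mas} shows that the projectivization of $j_H$ is discrete, faithful and geometrically finite, with $c$ parabolic.

\subsection{Counting zeros}

\begin{lem}\label{l.hurwitz}
There is $K=K(d)$ with the following property. If $R\geq1$, $\max_l|\lambda_l|\leq1/R$, and $F$ has no zero in the open disc of radius $R$ around $s\in\C$, then $\dist([A^s],[E_1])\leq K/R$.
\end{lem}

\begin{proof}
Consider the solutions $y$ of the equations $\prod_l(\partial-\mu_l)y=0$, with $|\mu_l|\leq1$, that have no zero in the open unit disc and are normalized by $\max_{a<d}|y^{(a)}(0)|=1$. By Hurwitz's theorem they form a compact family, so $|y(0)|$ is bounded below on it. Applying this to $y(u)=F(s+Ru)$ gives $|F^{(a)}(s)|=O(R^{-a}|F(s)|)$ for $a<d$.

The identities $\partial A^s=C(\lambda)A^s=A^sC(\lambda)$ give, for $a\leq b$,
\[
(A^s)_{ab}=\prod_{l<a\text{ or }l>b}(\partial-\lambda_l)\,F(s).
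\]
So all entries of $A^s$ other than $F(s)$ are $O(|F(s)|/R)$.
\end{proof}

\begin{prop}\label{p.zeros}
There are $R>1$ and $\eta_0>0$ with the following property. Let $H\geq R$, and let $\lambda$ satisfy $\max_l|\lambda_l|\leq\eta_0$ and Definition \ref{d.adm}(1) for $k=1$. Assume that every zero $s\neq0$ of $F$ is at distance at least $R$ from the three lines $\Im s=0,\pm H$. Then $\rho_{\lambda,H}$ is $1$--Anosov and
\[
w(\rho_{\lambda,H})=\pm(n_+-n_-)\,[c],
\]
where $n_+$ and $n_-$ count the zeros of $F$ in the strips $0<\Im s<H$ and $-H<\Im s<0$, and the sign does not depend on $\lambda$.
\end{prop}

\begin{proof}
Let $\eta$ be small enough for Theorems \ref{t.anosov} and \ref{t.winding}. Choose $R$ such that $K/R\leq\eta/2$ and $\dist([e^{sN}],[E_1])\leq\eta/2$ for $|s|\geq R$. If $\eta_0\leq\min\{\eta,1/R\}$, then Lemma \ref{l.hurwitz} gives condition (3) of Definition \ref{d.adm}, as well as condition (2) for $|s|\geq R$. For $|s|\leq R$ condition (2) holds if $\eta_0$ is small. Thus the pair $(\lambda,A^{\ii H})$ is $(1,\eta)$--admissible.

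Put $\Lambda=(H-1)\Re(\lambda_1-\lambda_d)$. We apply the argument principle to long rectangles in the strips $1<\Im s<H$ and $-H<\Im s<-1$, which contain $n_+$ and $n_-$ zeros. In each strip the two vertical sides contribute $\Lambda$ in the limit, so
\[
2\pi n_+=\var\frac{F(\cdot+\ii)}{F(\cdot+\ii H)}+\Lambda,\qquad2\pi n_-=\var\frac{F(\cdot-\ii H)}{F(\cdot-\ii)}+\Lambda .
\]
Hence $\var Q=2\pi(n_--n_+)$, and Theorem \ref{t.winding} concludes the proof.
\end{proof}

\subsection{Placing the zeros}
We let $d-1$ of the exponents tend to $0$ at the same rate, and the last one more slowly. The last exponent acts as a delay: it translates the zeros with positive real part and removes the others.

\begin{lem}\label{l.delay}
Fix $H>0$ and $h\in\R$. Let $\nu=\nu(\eps)\in\C^{d-1}$ converge, as $\eps\to0$, to a vector with distinct entries. Set
\[
L=\eps^{-1/3}+\ii h,\qquad\lambda=(\eps\nu_1,\ldots,\eps\nu_{d-1},-1/L).
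\]
For every small $\sigma_0>0$ the following hold when $\eps$ is small.
\begin{enumerate}
\item $F$ has no zero $s\neq0$ with $|\Im s|\leq2H$ and $\Re s\leq\sigma_0/\eps$.
\item For $|\Im\sigma|\leq1$ and $\Re\sigma\geq\sigma_0/2$,
\[
\frac{\eps^{d-2}}{L}F\Big(\frac\sigma\eps+L\Big)=\sum_{l<d}\big(1+O(\eps^{4/3})\big)\,q_l(\nu)\,e^{\nu_l\sigma}+O\big(e^{-\eps^{-1/2}\Re\sigma}\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(2) We use \eqref{e.F}. For $l<d$ we have $q_l(\lambda)=\eps^{2-d}q_l(\nu)L/(1+\lambda_lL)$, and
\[
\frac{e^{\lambda_lL}}{1+\lambda_lL}=1+O(|\lambda_lL|^2)=1+O(\eps^{4/3}).
\]
The term $l=d$ contributes $O(|\eps L|^{d-2}|e^{-\sigma/(\eps L)}|)$, and $\Re(\sigma/(\eps L))\geq\frac12\eps^{-2/3}\Re\sigma$.

(1) Let $|\Im s|\leq2H$. Suppose first that $\Re s<0$ and $|s|\geq\eps^{-1/2}$. Then the term $l=d$ in \eqref{e.F} has modulus at least $\exp(\eps^{1/3}|s|/2)$, while the others are $O(\eps^{1-d}e^{O(\eps|s|)})$. So $F(s)\neq0$.

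In the remaining cases $|s|\leq2\sigma_0/\eps$. The fundamental solution with exponents $\eps\nu$ has the form $u^{d-2}\chi(u)/(d-2)!$, where $|\chi(u)-1|\leq1/10$ for $|u|\leq2\sigma_0/\eps$ if $\sigma_0$ is small. Since it equals $(\partial+1/L)F$, we have
\[
F(s)=\frac{s^{d-1}}{(d-2)!}\int_0^1(1-v)^{d-2}\,\chi\big((1-v)s\big)\,e^{-vs/L}\,dv .
\]
Where $v|s|\leq\eps^{-1/2}$ we have $\Im(vs/L)=o(1)$, so the argument of the integrand is less than $\pi/4$ in absolute value. This settles the case $|s|\leq\eps^{-1/2}$. If $|s|\geq\eps^{-1/2}$ and $\Re s>0$, the range $v|s|\leq\eps^{-1/2}$ contributes at least a constant times $|L/s|$ to the real part of the integral. The rest of the integral is $O(|L/s|\exp(-\eps^{-1/6}/2))$. Again $F(s)\neq0$.
\end{proof}

\subsection{The proof of Theorem \ref{thmB}}
Let $R$ be as in Proposition \ref{p.zeros}. In both parts we exhibit paths $\eps\mapsto\lambda(\eps)$ tending to $0$, along which the proposition applies for all small $\eps$, with $H$ fixed. Each path $\rho_{\lambda(\eps),H}$ then lies in a single component, whose closure contains $\tau\circ j_H$. We normalize determinants continuously along the paths, with the same normalization at $\eps=0$. As $H\geq R$, only the zeros with $|\Im s|\leq2H$ matter. By Lemma \ref{l.delay}(1), those different from $0$ have the form $s=\sigma/\eps+L$ with $\Re\sigma\geq\sigma_0/2$ and $\Im\sigma=O(\eps)$.

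\smallskip\noindent\textbf{Part (1).}
Let $d=3$ and fix a large $H>(2M+1)R$. For $1\leq m\leq M$ set
\[
b=\frac{H}{m+1/2},\qquad h=0,\qquad\nu_1=-\nu_2=\frac{\pi\ii}{1+\ii\eps b}.
\]
Then $0<\Re\nu_1=O(\eps)$, so $\Re\lambda_1>\Re\lambda_2>\Re\lambda_3$. We have $q_2(\nu)=-q_1(\nu)$ and $|e^{\nu_1\sigma}|=O(e^{O(\eps)\Re\sigma})$ for $|\Im\sigma|\leq1$. So by Lemma \ref{l.delay}(2) the equation $F(\sigma/\eps+L)=0$ takes the form
\[
e^{2\nu_1\sigma}=1+O(\eps^{4/3}),
\]
uniformly in the half-strip considered there. By Rouch\'e's theorem the relevant solutions are simple and equal to $\sigma=n(1+\ii\eps b)+O(\eps^{4/3})$, with $n\geq1$ an integer.

The corresponding zeros of $F$ have imaginary parts $nb+o(1)$. These are at distance at least $b/2-o(1)>R$ from $0$ and $\pm H$, and exactly $m$ of them lie between $0$ and $H$. By Proposition \ref{p.zeros} the representations $\rho_{\lambda,H}$ are $1$--Anosov, hence Borel Anosov since $d=3$. Their winding class is $\pm m[c]$, with a sign independent of $m$.

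\smallskip\noindent\textbf{Part (2).}
Let $d=6$ and fix a large $H>2R$. For $a>0$ set
\[
h=H/2,\qquad\nu=\big(a,\ \ii,\ -\ii,\ \tfrac32\ii,\ -\tfrac32\ii\big).
\]
Then $\lambda_1$ has strictly the largest real part and $\lambda_6$ strictly the smallest. The fundamental solution with exponents $\nu$ is the real function
\[
y_a(\sigma)=\sum_lq_l(\nu)e^{\nu_l\sigma}=\int_0^\sigma e^{a(\sigma-u)}y_*(u)\,du,\qquad y_*(u)=\tfrac45\big(\sin u-\tfrac23\sin\tfrac{3u}2\big).
\]
The term $e^{a\sigma}$ dominates for large $\Re\sigma$, so the number $n(a)$ of positive zeros of $y_a$ is finite. As $a\to0$, the function $y_a$ converges locally uniformly to
\[
\tfrac45\big(1-\cos\sigma-\tfrac49(1-\cos\tfrac{3\sigma}2)\big),
\]
which is positive on $\pi+4\pi\Z$ and negative on $2\pi+4\pi\Z$. Therefore $n(a)\to\infty$.

The positive zeros of $y_a$ are simple for all but countably many $a$. Indeed $y_a'-ay_a=y_*$, so a multiple zero belongs to the countable set of zeros of $y_*$. For fixed $\sigma>0$ the function $a\mapsto y_a(\sigma)$ is analytic, and it is positive for large $a$ because $y_*(u)>0$ for small $u>0$.

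Fix such an $a$, and take $\sigma_0$ smaller than the first positive zero of $y_a$. The right hand side of Lemma \ref{l.delay}(2) has no zeros with $\Re\sigma$ large, uniformly in $\eps$. On bounded sets it equals $y_a+O(\eps^{4/3})$. By Rouch\'e's theorem, in a fixed thin neighbourhood of $[\sigma_0/2,\infty)$ it has exactly $n(a)$ zeros, each within $O(\eps^{4/3})$ of a real zero of $y_a$. So $F$ has exactly $n(a)$ nontrivial zeros with $|\Im s|\leq2H$, all of imaginary part $H/2+o(1)$. By Proposition \ref{p.zeros} the representations $\rho_{\lambda,H}$ are $1$--Anosov with winding class $\pm n(a)[c]$.

The limit $\tau\circ j_H$ does not depend on $a$, and $n(a)$ is unbounded. By Lemma \ref{l.class} this proves the claim for $d=6$. For $d>6$ we add a trivial summand to the representations in $\SL(6,\C)$. Since their top singular value grows exponentially, the sums are $1$--Anosov, with the same boundary map $\xi^1$.\qed

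\begin{proof}[Proof of Corollary \ref{corC}]
A $1$--Anosov representation in $\SL(d,\C)$ is $2$--Anosov in $\SL(2d,\R)$, and remains so after adding a trivial summand. The planes $\xi^2(x)$ are the complex lines $\xi^1(x)$, so they carry an invariant orientation. By continuity such an orientation exists on the whole component, and the winding class of Section \ref{s.class} is defined and constant on it, up to sign. If the component contains a $1$--Anosov representation, the inclusion $\xi^1\subset\xi^2$ and Lemma \ref{l.class}(3) force this class to vanish. The claims follow from Theorem \ref{thmA} with $d=3$ and Theorem \ref{thmB}(2) with $d=6$.
\end{proof}

\section{Examples and open questions}\label{s.ex}

\subsection{The simplest exotic component}
The classes $\pm[c]$ can be reached without making the eigenvalues of $c$ complex.

\begin{example}
Let $d=3$, $\nu=(1,0,-1)$, $\omega=e^{2\pi\ii/3}$ and $z=(1,-b\omega,\omega^2)$ with $b>0$ large. In the notation of Section \ref{s.exotic},
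\[
f_+(\sigma)=\tfrac12e^\sigma+b\omega+\tfrac12\omega^2e^{-\sigma},\qquad f_-(\sigma)=\tfrac12e^\sigma+b^{-1}\omega^2+\tfrac12\omega e^{-\sigma}.
\]
The argument of $f_+$ passes from $4\pi/3$ through $2\pi/3$ to $0$. In $f_-$ the middle term is negligible, and the argument passes from $2\pi/3$ to $0$. The denominator of $Q$ is positive, so $\var Q=-2\pi$. For small $\eps$ we obtain a Borel Anosov representation with winding class $\pm[c]$. The representations $\rho_\lambda$ can be chosen real for real $\lambda$, and then this example arises from a real representation by bending along $c$ with an element of order three.
\end{example}

\subsection{Accumulation in low dimension}
For $d=2$ the zeros of $F$ are symmetric about the origin, so $n_+=n_-$ in Proposition \ref{p.zeros}. This agrees with the connectedness of quasi-Fuchsian space. For $d=3$ the zeros that we use lie close to an arithmetic progression, which has to jump over the line $\Im s=H$. This is why, for fixed $H$, our construction only gives finitely many components.

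\begin{question}
Can infinitely many components of $1$--Anosov representations in $\SL(d,\C)$ accumulate when $d=3,4,5$?
\end{question}

\subsection{Classifying components}
We have determined the image of the winding class, but not its fibers.

\begin{question}
Are there only finitely many components of Anosov representations in $\SL(3,\C)$ with a given winding class?
\end{question}

Finally, by Lemma \ref{l.class}(3) our invariant says nothing about real $1$--Anosov representations.

\begin{question}
Do the $1$--Anosov representations of $\G$ in $\SL(d,\R)$, or the $k$--positive ones, form finitely many components?
\end{question}

\end{document}
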